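\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{hyp}{Hypothesis}
\theoremstyle{definition}
\newtheorem{rmk}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\ii}{{\rm i}}
\newcommand{\db}{\bar\partial}
\newcommand{\Dom}{\partial_{\omega}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\GG}{\mathcal G}
\newcommand{\SSS}{\mathcal S}
\newcommand{\EE}{\mathcal E}
\newcommand{\gp}{\mathfrak p}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cat}{cat}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}
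\DeclareMathOperator{\im}{Im}

\begin{document}

\title{\bf Response solutions and resonant tori of any codimension\\
for arbitrary analytic perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider $r$ rotators under a small analytic quasi-periodic forcing, and
resonant tori of multiplicity $r$ in analytic nearly integrable Hamiltonian
systems satisfying Kolmogorov's condition. We prove that there are at least
$r+1$ response solutions, respectively $r+1$ surviving lower-dimensional tori,
for almost every frequency vector and all small values of the perturbation
parameter outside an exponentially small set. The same holds, for every small
value of the parameter, for all frequency vectors outside a set whose measure
tends to zero. The perturbation is arbitrary, neither convexity nor
reversibility is assumed, and the number of frequencies is unrestricted.
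We show in fact that, for almost every frequency vector, every formal solution
is approximated to any order by true ones. The main step is a uniqueness
theorem, proved by passing through nearby frequency vectors whose small
divisors occupy only a few scales.
\end{abstract}

\section{Introduction}\label{sec:1}

Let $r$ rotators be driven by a small quasi-periodic force, according to
\begin{equation}\label{eq:rot}
\ddot\beta=-\e\,\partial_\beta f(\om t,\beta),\qquad \beta\in\T^r,
\end{equation}
where $\T=\R/2\pi\Z$, $\om\in\R^d$ and $f:\T^{d}\times\T^r\to\R$ is
real-analytic. A \emph{response solution} is a quasi-periodic solution with
frequency vector $\om$. For $\e=0$ every constant is one. We ask whether some
of these survive for $\e\ne0$ when nothing else is known about $f$.

The difficulty is that the small divisors depend on the solution of the
bifurcation equation, which is not under control if $f$ is degenerate.
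Corsi and Gentile \cite{CG1} overcame it for $r=1$: they obtained one response
solution for every Bryuno vector $\om$ and all small $\e$. In \cite{CG2} they
treated any $r$, provided $f$ is even in its first argument. In both cases one
selects an extremum of an effective potential, where the correction to the
small divisors has a favourable sign. For $r\ge2$ and general $f$ the
correction also contains a gyroscopic term, and the sign is lost.

Equation \eqref{eq:rot} is a model for the break-up of resonant tori of
\begin{equation}\label{eq:ham}
H(\varphi,J)=H_0(J)+\e f(\varphi,J,\e),\qquad
(\varphi,J)\in\T^n\times\R^n,\quad n=d+r .
\end{equation}
An unperturbed torus with $r$ independent resonances is foliated by
$d$-dimensional tori. A long-standing conjecture, recalled in \cite{CG2},
says that, if $H_0$ is convex, for most such families at least $r+1$ tori
survive any small perturbation. It was proved by Bernstein and Katok \cite{BK}
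for $d=1$ and by Cheng \cite{C1,C2} for $r=1$. For other values of $d$ and $r$
the known results require non-degeneracy of the perturbation
\cite{T,CW,CKLY,LY,G}. There are also persistence theorems for a single torus
and arbitrary perturbations for certain non-convex $H_0$; see \cite{PK,CFG}
for $r=1$ and \cite{Tr} for any $r$.

We prove the conjecture for all $d$ and $r$, where ``most'' means that, for
each fixed $f$, the measure of the excluded frequency vectors tends to zero
with $\e$. Convexity can be replaced by Kolmogorov's condition. We also prove
a statement at fixed frequency, and both results hold for \eqref{eq:rot} as
well. Unlike \cite{CG1,CG2,C1}, we do not obtain all small $\e$ for each
prescribed $\om$, and our thresholds depend on $f$ itself, not only on its norm.

The Lindstedt series reduces the problem to finding critical points of a
formal potential. We show that there are always $r+1$ of them, given by series
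in fractional powers of $\e$; such series were used in \cite{GGG}. These
critical points may be degenerate to all orders. One is then left with a
bifurcation function $R$ which is flat at $\e=0$, and has to prove that it is
zero. When the normal frequencies vanish formally this is a convergence
statement, as in \cite[Section 6]{CG1} and \cite{EFK}. In general, however,
resonances accumulate at $\e=0$, and Borel summability, established in
\cite{CGGG} for hyperbolic tori with two frequencies, is not available.
The new idea is to let $\om$ move. Flatness on a set of frequencies of positive
measure spreads to all sufficiently non-resonant frequencies nearby. These
include vectors extremely close to $\nu_0/Q+(\delta,\delta^2,\dots,\delta^d)$,
with $\nu_0\in\Z^d$ and $\delta\ll1/Q$, whose small divisors up to a high order
occupy only $d+1$ scales. For such vectors the smallness of $R$ can be carried
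from $\e=0$ to a fixed $\e$. Since they accumulate at the original frequency,
$R$ vanishes there by continuity.

Several tools are borrowed. The counterterms are Moser's \cite{M}. The
reduction of a degenerate system to one of maximal rank follows Artin \cite{A}
and Tougeron \cite{To}. Quasi-analyticity in the frequency through boundary
uniqueness theorems is due to Marmi and Sauzin \cite{MS}; see also \cite{CMS}.
The use of almost holomorphic functions is in the spirit of Dyn'kin \cite{D},
and that of rational approximations in the spirit of Lochak \cite{L}.

\section{Results}\label{sec:2}

Throughout, $d,r\ge1$ are arbitrary. We write $\Dom=\om\cdot\partial_\theta$
for $\theta\in\T^d$, and $\av{\cdot}$ for the average over $\theta$. We use the
$\ell^1$ norm for $\nu\in\Z^d$ and the sup norm for $\om$. The Lebesgue measure
of a set $S$ is $|S|$.

\begin{defi}\label{def:ab}
Let $\Omega\subset\R^d$ be open. A measurable set $\EE\subset\Omega\times\R$
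is \emph{abundant} if
\begin{itemize}
\item[(i)] for almost every $\om\in\Omega$ there is $a>0$ such that, for all
small $\rho>0$,
\[
|\{\e\in[-\rho,\rho]:(\om,\e)\notin\EE\}|\le\exp(-\rho^{-a});
\]
\item[(ii)] for every bounded open $\Omega'\subset\Omega$ one has
$|\{\om\in\Omega':(\om,\e)\notin\EE\}|\to0$ as $\e\to0$.
\end{itemize}
\end{defi}

\begin{theorem}\label{thm:rot}
For every real-analytic $f:\T^d\times\T^r\to\R$ there is an abundant set
$\EE\subset\R^d\times\R$ such that, for $(\om,\e)\in\EE$, equation
\eqref{eq:rot} has at least $r+1$ distinct response solutions
$\beta(t)=\beta_0+b(\om t)$. The functions $b$ are analytic and $O(\e)$ in a
complex strip. The width of the strip and the implied constant depend on $\om$
but not on $\e$.
\end{theorem}

For \eqref{eq:ham} we make the following assumption, which is locally
Kolmogorov's condition $\det\partial_J^2H_0\ne0$.

\begin{hyp}\label{hyp1}
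$H_0$ is real-analytic on an open set $\mathcal J\subset\R^n$, and
$\partial_JH_0$ is a diffeomorphism onto its image. The function $f$ is
real-analytic near $\T^n\times\mathcal J\times\{0\}$.
\end{hyp}

A linear symplectic change of variables, with integer coefficients, puts the
frequency vectors with a given resonance module of rank $r$ in the form
$(\om,0)$, $\om\in\R^d$. Let $\Omega$ be the set of $\om$ such that
$(\om,0)=\partial_JH_0(J_0(\om))$ for some $J_0(\om)\in\mathcal J$.

\begin{theorem}\label{thm:ham}
Assume Hypothesis \ref{hyp1}. There is an abundant set
$\EE\subset\Omega\times\R$ such that, for $(\om,\e)\in\EE$, the Hamiltonian
\eqref{eq:ham} has at least $r+1$ distinct invariant tori
\begin{equation}\label{eq:tori}
\varphi=(\theta,\beta_0)+u(\theta),\qquad J=J_0(\om)+v(\theta),\qquad
\theta\in\T^d,
\end{equation}
on which the flow is $\dot\theta=\om$. The functions $u,v$ are analytic and
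$O(\e)$ in a complex strip, in the same sense as in Theorem \ref{thm:rot}.
\end{theorem}

Both theorems follow from a result in which the Hamiltonian structure plays
no role. Let $\mathcal U\subset\R^m$ and $\Omega\subset\R^d$ be open, let $X$ be
real-analytic near $\T^d\times\mathcal U\times\Omega\times\{0\}$, and consider
\begin{equation}\label{eq:gen}
\Dom z=\mu X(\theta,z,\om,\mu),\qquad z:\T^d\to\R^m .
\end{equation}
A \emph{formal solution} is a series $\hat z=\sum_{j\ge0}\eta^jz_j(\theta)$,
with real-analytic coefficients and constant $z_0\in\mathcal U$, which solves
\eqref{eq:gen} order by order with $\mu=\eta^q$, for some integer $q\ge1$.
For rational $\kappa\in(0,1]$ set
\[
D_\kappa=\{\om\in\R^d:|\om\cdot\nu|\ge\kappa|\nu|^{-d}
\ \text{ for all }\nu\in\Z^d\setminus\{0\}\}.
\]
The union of these sets has full measure.

\begin{theorem}\label{thm:gen}
There is a null set $\mathcal N\subset\Omega$ with the following property.
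Let $\om_*\in D_\kappa\cap\Omega\setminus\mathcal N$ and let $\hat z$ be a formal
solution for $\om=\om_*$. After replacing $\eta$ by a suitable power of itself,
for every $N_0$ there are $\sigma,\eta_0,a>0$, an open cube $B$ centred at
$\om_*$, a measurable set $\SSS\subset(B\cap D_\kappa)\times(0,\eta_0]$, and
real-analytic functions $z(\cdot;\om,\eta)$, bounded on $|\im\theta|<\sigma$ and
$C^\infty$ in $(\om,\eta)\in B\times[0,\eta_0]$, such that
\begin{itemize}
\item[(i)] $z(\cdot;\om_*,\eta)=\hat z+O(\eta^{N_0})$, and $z-\av z=O(\eta^q)$;
\item[(ii)] for $(\om,\eta)\in\SSS$ the function $z$ solves \eqref{eq:gen} with
$\mu=\eta^q$, and the linearised equation is reducible to constant coefficients;
\item[(iii)] for $0<\rho\le\eta_0$ and $\bar\om\in B\cap D_\kappa$, the sets
\[
\{\eta\in(0,\rho]:(\bar\om,\eta)\notin\SSS\},\qquad
\{\om\in B\cap D_\kappa:(\om,\rho)\notin\SSS\}
\]
have measure at most $\exp(-\rho^{-a})$.
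\end{itemize}
\end{theorem}

In Section \ref{sec:3} we reduce \eqref{eq:gen} to a finite-dimensional
bifurcation equation. Sections \ref{sec:4} and \ref{sec:5} contain two
uniqueness results, one in the frequency and one in the perturbation parameter.
They are combined in Section \ref{sec:6} to prove Theorem \ref{thm:gen}.
In Section \ref{sec:7} we construct $r+1$ formal solutions and deduce Theorems
\ref{thm:rot} and \ref{thm:ham}. The letters $c,C$ denote positive constants,
which may change from line to line.

\section{Counterterms and small divisors}\label{sec:3}

Given $\kappa$, fix $\gamma\in(0,1]$ so small that, for all $\nu\ne0$,
\begin{equation}\label{eq:gamma}
\gamma_\nu:=\gamma\exp(-|\nu|^{1/4})\le\tfrac12\kappa|\nu|^{-d}\le\tfrac12 ,
\end{equation}
and set
$\GG=\{\om\in\R^d:|\om\cdot\nu|\ge\gamma_\nu\text{ for all }\nu\ne0\}
\supset D_\kappa$.
For a complex $m\times m$ matrix $\Lambda$, let $\Sigma(\Lambda)$ consist of its
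eigenvalues and their differences, including $0$. For $\om\in\C^d$ we call
$(\om,\Lambda)$ \emph{$K$-non-resonant} if
\[
|\ii\om\cdot\nu-\lambda|\ge\gamma_\nu^2\qquad
\text{for all }\lambda\in\Sigma(\Lambda),\ 0<|\nu|\le K,
\]
and \emph{non-resonant} if this holds for every $K$.

Given parameters $(\om,y,\Lambda,\mu)$, we look for a vector $u(\theta)$, a matrix
$P(\theta)$, a constant vector $F_0$ and a constant matrix $F_1$ which annihilate
\begin{equation}\label{eq:E}
\begin{aligned}
E_1&=\Dom u-\mu X(\theta,y+u,\om,\mu)-F_0-F_1u,\\
E_2&=\Dom P-\big(\mu\,\partial_zX(\theta,y+u,\om,\mu)+F_1\big)P+P\Lambda .
\end{aligned}
\end{equation}
If moreover the \emph{bifurcation equation} $F:=(F_0,F_1)=0$ holds, then $y+u$
solves \eqref{eq:gen}, and $P$ reduces the linearised equation to the constant
matrix $\Lambda$.

Below, $\partial$ and $\db$ are Wirtinger derivatives. A function is
\emph{symmetric} if it commutes with complex conjugation of all its arguments,
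and \emph{flat} at a point if all its derivatives, of order zero included,
vanish there. The following version of Moser's theorem is proved in Appendix
\ref{app}.

\begin{lemma}\label{lem:kam}
Let $O\subset\Omega$ and $Y\subset\mathcal U$ be compact boxes. There are
$\sigma>0$, a complex product neighbourhood of $O\times Y\times\{0\}\times\{0\}$,
and on it a symmetric $C^\infty$ function $U=(u,P,F_0,F_1)$ of
$(\om,y,\Lambda,\mu)$, with $u,P$ holomorphic and bounded on $|\im\theta|<\sigma$
and $\|P-1\|\le1/2$, such that
\begin{itemize}
\item[(a)] $U$ is holomorphic in $(y,\mu)$, and $U=(0,1,0,\Lambda)$ for $\mu=0$;
\item[(b)] $\db_\Lambda U$ is flat wherever $\Lambda=0$;
\item[(c)] if $(\om,\Lambda)$ is $K$-non-resonant, $\db U$ and its derivatives
are bounded by $C\exp(-K^{1/3})$, with $C$ depending on the order of the
derivative but not on $K$ or on the point;
\item[(d)] $E_1$ and $E_2$ are flat, as functions of the parameters, wherever
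$(\om,\Lambda)$ is non-resonant.
\end{itemize}
\end{lemma}

\section{Vanishing of the bifurcation function: part 1}\label{sec:4}

We first study the dependence on $\om$. We use the Riesz--Privalov theorem
\cite[Chapter 6]{P}: a function which is holomorphic in a Jordan domain with
rectifiable boundary, continuous on its closure, and zero on a boundary set of
positive length, vanishes identically.

\begin{lemma}\label{lem:priv}
Let $\om_*\in D_\kappa$, and let $B_\rho$ be the closed real cube of centre
$\om_*$ and half-side $\rho$, with $\rho$ small in terms of $\kappa$ and $d$.
Let $b$ be $C^1$ on the complex polydisc of centre $\om_*$ and radius $5\rho$,
with $\db b=0$ wherever $(\om,0)$ is non-resonant. If $\om_*$ is a density point
of the real zero set of $b$, then $b=0$ on $\GG\cap B_\rho$.
\end{lemma}

\begin{proof}
Let $I$ be a segment crossing $B_\rho$ in the direction of the $j$-th axis and
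meeting $\GG$. The conditions defining $\GG$ with $\nu_j=0$ hold on all of $I$.
Any other condition removes a length at most $2\gamma_\nu$, and by
\eqref{eq:gamma} it removes nothing unless $|\nu|^{d+1}\ge\kappa/2\rho$.
Hence $|I\setminus\GG|\le\rho^2$.

Complexify $\om_j$ and consider the Lipschitz domain over $I$ defined by
\[
\dist(\re\om,I\cap\GG)<\im\om_j<3\rho .
\]
If $\om$ lies in it and $\om'$ is a point of $I\cap\GG$ nearest to $\re\om$, then
\[
\gamma_\nu\le|\om'\cdot\nu|\le|\re\om\cdot\nu|+|\nu_j|\im\om_j
\le\sqrt2\,|\om\cdot\nu| .
\]
So $(\om,0)$ is non-resonant and $b$ is holomorphic in the domain, whose boundary
contains $I\cap\GG$. Therefore $b$ is either zero on $I\cap\GG$, or non-zero
almost everywhere on it.

Suppose that $b\ne0$ at a point of $\GG\cap B_\rho$. Applying this alternative in
the $d$ directions in turn, and Fubini's theorem, we find that
$\GG\cap\{b\ne0\}$ fills a fraction at least $(1-\rho)^d>1-2^{-d}$ of $B_\rho$.
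In particular it meets $B_{\rho/2}$, and the argument can be repeated.
Thus $b\neq0$ on more than half of each cube $B_{2^{-l}\rho}$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:sec}
Let $\mathcal B$ be a countable ring of symmetric $C^\infty$ functions
$b(\om,\xi)$ on a conjugation-invariant open set
$\mathcal O\subset\C^d\times\C^l$. Assume that they are holomorphic in $\xi$,
that $\db_\om b=0$ wherever $(\om,0)$ is non-resonant, and that $\mathcal B$ is
stable under each $\partial_{\xi_j}$. Then, for almost every $\om_*\in D_\kappa$
and every real $\xi_*$ with $(\om_*,\xi_*)\in\mathcal O$, there are a cube $B$
centred at $\om_*$ and a smooth real function $\xi(\om)$ on $B$, with
$\xi(\om_*)=\xi_*$, such that for all $b\in\mathcal B$
\[
b(\om_*,\xi_*)=0\quad\Longrightarrow\quad
b(\om,\xi(\om))=0\ \text{ for all }\om\in\GG\cap B .
\]
\end{lemma}

\begin{proof}
Take $b\in\mathcal B$, a finite tuple $h$ of elements of $\mathcal B$, and a real
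open box $V\times V'\subset\mathcal O$ with rational vertices. Let $Z$ be the set
of $\om\in V$ such that $b(\om,\cdot)$ vanishes on $\{\xi\in V':h(\om,\xi)=0\}$.
It is measurable, since $V\setminus Z$ is the projection of a $\sigma$-compact
set. We discard the points of $Z$ which are not density points of $Z$. As there
are countably many choices, we have discarded a null set.

Let $\om_*$ be a remaining point, and let
$\mathfrak q=\{b\in\mathcal B:b(\om_*,\xi_*)=0\}$. Choose
$h=(h_1,\dots,h_s)$ in $\mathfrak q$ whose $\xi$-gradients at $(\om_*,\xi_*)$ form
a basis of the span of all gradients of elements of $\mathfrak q$. Split
$\xi=(\xi',\xi'')$, with $\xi'=(\xi_1,\dots,\xi_s)$ after reordering, so that
$\partial_{\xi'}h$ is invertible there. The operators
\[
D_jb=\det\frac{\partial(h,b)}{\partial(\xi',\xi_j)},\qquad j>s,
\]
preserve $\mathfrak q$, by the choice of $h$. They are vector fields spanning the
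tangent spaces of the analytic manifold $\{h(\om_*,\cdot)=0\}$ near $\xi_*$. So
each $b\in\mathfrak q$ is flat at $\xi_*$ along this manifold, and vanishes on it
near $\xi_*$. Hence $\om_*$ belongs to one of the sets $Z$ associated with $b$
and $h$, with $\xi_*\in V'$, and is a density point of it.

Solve $h(\om,\xi',\xi''_*)=0$ for $\xi'$, with $\om$ complex and near $\om_*$.
This defines a symmetric smooth function $\xi(\om)$, and $\db\xi=0$ wherever
$(\om,0)$ is non-resonant. Lemma \ref{lem:priv} applies to $b(\om,\xi(\om))$ for
each $b\in\mathfrak q$, with $\rho$ independent of $b$.
\end{proof}

\section{Vanishing of the bifurcation function: part 2}\label{sec:5}

This section contains the main step. Let $\om_*\in D_\kappa$. Let $R$ and finitely
many functions $e_j$ be $C^\infty$ in $(\om,\eta)$, for real $\om$ near $\om_*$
and complex $\eta$ near $0$, and set
\begin{equation}\label{eq:lambda}
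\lambda_j(\om,\eta)=\eta^{q_j}e_j(\om,\eta),\qquad
\text{with integers }q_j\ge1\text{ and }e_j(\om_*,0)\ne0 .
\end{equation}
We say that $\eta$ is \emph{$K$-regular} for $\om$ if
$|\ii\om\cdot\nu-\lambda_j(\om,\eta)|\ge\gamma_\nu^2$ for all $j$ and
$0<|\nu|\le K$.

\begin{defi}\label{def:prop}
$R$ has \emph{property 1} if, for all $\om\in\GG$ near $\om_*$, the function
$R(\om,\cdot)$ is flat at $\eta=0$ and satisfies
$|\db_\eta R|\le C\exp(-K^{1/3})$ at $K$-regular points, with $C$ independent of
$\om$, $\eta$ and $K$.
\end{defi}

Take a small open cube $B$ centred at $\om_*$ and a small $\eta_0>0$. We work in
$|\eta|\le2\eta_0$ and set
\begin{equation}\label{eq:S}
\SSS=\big\{(\om,\rho)\in(B\cap D_\kappa)\times(0,\eta_0]:\
|\ii\om\cdot\nu-\lambda_j(\om,\eta)|\ge\gamma_\nu\ \text{ for all }j,\ \nu\ne0,\
|\eta|=\rho\big\}.
\end{equation}

For $\rho=0$ and $\om=\om_*$, the function
$\phi\mapsto\re\big(e^{\ii q_j\phi}e_j(\om,\rho e^{\ii\phi})\big)$ has $2q_j$
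zeros, all simple. They persist and depend smoothly on $(\om,\rho)$. So on the
circle $|\eta|=\rho$ there are $2q_j$ \emph{crossing points}, where $\lambda_j$ is
imaginary. At each of them $\lambda_j=\ii M(\om,\rho)$, where $M$ is $\rho^{q_j}$
times a smooth non-vanishing real function. In particular
\begin{equation}\label{eq:M}
|\partial M/\partial\rho|\ge c\rho^{q_j-1},\qquad
|\partial M/\partial\om|\le C\rho .
\end{equation}
Let $|\eta|=\rho$, and let $\eta'$ be the nearest crossing point of $\lambda_j$ on
that circle, with value $\ii M$. Then
$|\re\lambda_j(\om,\eta)|\ge c\rho^{q_j-1}|\eta-\eta'|$ and
$|\lambda_j(\om,\eta)-\ii M|\le C\rho^{q_j-1}|\eta-\eta'|$. Hence
\begin{equation}\label{eq:cross}
|\ii x-\lambda_j(\om,\eta)|\ge c\big(|x-M|+\rho^{q_j-1}|\eta-\eta'|\big)
\qquad\text{for all }x\in\R .
\end{equation}

\begin{lemma}\label{lem:meas}
The set $\SSS$ satisfies the bounds in Theorem \ref{thm:gen}(iii).
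\end{lemma}

\begin{proof}
If the condition in \eqref{eq:S} fails for $(j,\nu)$ at a radius $\rho'\le\rho$,
then $|\nu|\ge c\rho^{-1/d}$ by \eqref{eq:gamma}. Moreover
$|\om\cdot\nu-M(\om,\rho')|\le C\gamma_\nu$ for one of the functions $M$, by
\eqref{eq:cross}. By \eqref{eq:M}, this confines $\rho'$ to a set of measure at
most $C\gamma_\nu^{1/q_j}$ when $\om$ is fixed, and $\om$ to a set of measure at
most $C\gamma_\nu$ when $\rho'$ is fixed. Summing over $\nu$ gives the bounds,
with $a=1/(5d)$.
\end{proof}

We write $D(\eta,w)$ for the disc of centre $\eta$ and radius $w$.

\begin{lemma}\label{lem:chain}
Let $R$ be a $C^1$ function on a disc of radius at most $1$, with $|R|\le1$.
Let $\Gamma$ be a rectifiable path from $\eta'$ to $\eta''$, and let $w>0$ be a
$1$-Lipschitz function on $\Gamma$ such that the discs $D(\eta,w(\eta))$,
$\eta\in\Gamma$, lie in the domain of $R$. Assume that $|\db R|\le e^{-A}$ on
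these discs and $|R|\le e^{-A}$ on $D(\eta',w(\eta')/8)$, with $A>0$. Then, with
absolute constants,
\[
|R|\le C\exp\big(-Ae^{-C(1+I)}\big)\quad\text{on }D(\eta'',w(\eta'')/8),
\qquad I=\int_\Gamma\frac{|d\eta|}{w(\eta)} .
\]
\end{lemma}

\begin{proof}
On a subdomain where $|\db R|\le\epsilon$, subtracting the Cauchy transform of
$\db R$ makes $R$ holomorphic and changes it by at most $C\epsilon$. So, if
$|\db R|\le\epsilon$ on $D(\eta,w)$ and $|R|\le\epsilon$ on $D(\eta,w/8)$,
Hadamard's three circles theorem gives $|R|\le C\epsilon^{1/3}$ on $D(\eta,w/2)$.
This disc contains $D(\eta_1,w(\eta_1)/8)$ if $|\eta_1-\eta|\le w(\eta)/4$.
At most $C(1+I)$ such steps lead from $\eta'$ to $\eta''$.
\end{proof}

\begin{lemma}\label{lem:freq}
Let $\om\in D_\kappa$, let $\tau\ge2$, and set $K=Q^\tau$, $\delta=Q^{-2\tau}$.
For every large integer $Q$ there is $\om'\in\GG$, with $|\om'-\om|\le2/Q$, such
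that for $0<|\nu|\le K$
\begin{itemize}
\item[(a)] $\dist(\om'\cdot\nu,Q^{-1}\Z)\le2Q^{-\tau}$;
\item[(b)] either $|\om'\cdot\nu|\ge1/(2Q)$, or
$\frac12\delta^i\le|\om'\cdot\nu|\le2|\nu|\delta^i$ for some $i\in\{1,\dots,d\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $\nu_0\in\Z^d$ with $|\om-\nu_0/Q|\le1/Q$, and set
\[
\om'=\nu_0/Q+(\delta,\delta^2,\dots,\delta^d)+\om'',\qquad|\om''|\le\delta^{d+1}.
\]
Then $|\om'\cdot\nu-\nu_0\cdot\nu/Q|\le2K\delta$. This gives (a), and the first
case of (b) if $\nu_0\cdot\nu\ne0$. If $\nu_0\cdot\nu=0$ and $\nu_i$ is the first
non-zero component of $\nu$, then
$|\om'\cdot\nu-\nu_i\delta^i|\le2K\delta^{i+1}\le\delta^i/2$, which gives the
second case.

For $|\nu|\le Q^{1/(d+2)}$ we have
$|\om'\cdot\nu|\ge\frac12\kappa|\nu|^{-d}\ge\gamma_\nu$. The other conditions
defining $\GG$ exclude a fraction of the vectors $\om''$ which is at most
$\delta^{-d-1}\sum_{|\nu|>Q^{1/(d+2)}}\gamma_\nu$, and this tends to zero as
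$Q\to\infty$.
\end{proof}

\begin{lemma}\label{lem:main}
If $R$ has property 1, and $B$ and $\eta_0$ are small enough, then
$R(\om,\rho)=0$ for all $(\om,\rho)\in\SSS$.
\end{lemma}

\begin{proof}
We may assume that $R$ is scalar, that $|R|\le1$, and that $C=1$ in Definition
\ref{def:prop}. Fix $(\om,\rho)\in\SSS$. Let $\tau\ge2$ be an integer with
$\tau\ge\max_jq_j$, to be chosen at the end, and take $Q$ large in terms of $\tau$.
Let $\om'\in\GG\cap B$ be given by Lemma \ref{lem:freq}. Until the last line,
$R$ and $\lambda_j$ are evaluated at $\om'$. \emph{All constants and exponents
below are independent of $\tau$ and $Q$.}

\smallskip\noindent\textbf{1. Location of the resonances.}
If $|\ii\om'\cdot\nu-\lambda_j|<\gamma_\nu^2$ then, as
$|\om'\cdot\nu|\ge\gamma_\nu$ and $\gamma_\nu\le1/2$,
\begin{equation}\label{eq:res}
\tfrac12|\om'\cdot\nu|\le|\lambda_j|\le\tfrac32|\om'\cdot\nu|,\qquad
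|\re\lambda_j|\le4|\lambda_j|^2 .
\end{equation}
Choose a ray $\Gamma=\{\arg\eta=\phi_0\}$ such that
$\re(e^{\ii q_j\phi_0}e_j(\om_*,0))\ne0$ for all $j$. If $B$ and $\eta_0$ are
small, the last inequality in \eqref{eq:res} fails in a sector around $\Gamma$.
So there is $\vartheta\in(0,1/4]$ such that $\db R=0$ on
$D(\eta,\vartheta|\eta|)$ for $\eta\in\Gamma$, $|\eta|\le3\eta_0/2$. Set
$\mathsf D(\ell)=D(\ell e^{\ii\phi_0},\vartheta\ell/8)$. By Lemma \ref{lem:chain},
for $\ell\le\ell'\le3\eta_0/2$,
\begin{equation}\label{eq:ray}
|R|\le e^{-A}\text{ on }\mathsf D(\ell)\quad\Longrightarrow\quad
|R|\le C\exp\big(-cA(\ell/\ell')^{C}\big)\text{ on }\mathsf D(\ell').
\end{equation}

Let $\rho_1\le\dots\le\rho_T$ be the numbers $c_0\delta^{i/q_j}$, for all $j$ and
$1\le i\le d$, and let $\rho_{T+1}=c_0/Q\ge\rho_T$. If $c_0$ is small and $C_0$
large, \eqref{eq:res} and Lemma \ref{lem:freq}(b) show that, for $1\le L\le K$,
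\begin{equation}\label{eq:clusters}
\eta\text{ is $L$-regular if}\quad|\eta|<\rho_{T+1}\quad\text{and}\quad
|\eta|\notin\bigcup_{p=1}^T[\rho_p,C_0L\rho_p].
\end{equation}
Note that $\rho_1\ge c_0K^{-2d}$. We shall find exponents $a_p\in(0,1/3)$ such that
\begin{equation}\label{eq:ind}
|R|\le\exp(-K^{a_p})\quad\text{on }\mathsf D(\rho_p/4),\qquad p=1,\dots,T+1 .
\end{equation}

\smallskip\noindent\textbf{2. The first disc.}
Let $0<|\eta|<\rho_1$ and $x=\log(1/|\eta|)$. Then $\eta$ is $K$-regular. It is
also $(x/2)^4$-regular, because \eqref{eq:res} requires
$\gamma_\nu\le C|\eta|$. Hence, with $l=\lfloor K^{1/13}\rfloor$,
\[
|\eta|^{-l}|\db R|\le\exp\big(lx-\max\{K^{1/3},(x/2)^{4/3}\}\big)\le1 .
\]
Indeed $lx\le(x/2)^{4/3}$ if $x\ge16l^3$, and $lx\le16l^4\le K^{1/3}$ otherwise.
As $R$ is flat at $0$, the function $\eta^{-l}R$ is smooth. The Cauchy--Pompeiu
formula for it on $D(0,\rho_1)$ gives $|R|\le C2^{-l}$ for $|\eta|\le\rho_1/2$.
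So \eqref{eq:ind} holds with $a_1=1/14$.

\smallskip\noindent\textbf{3. Crossing one scale.}
Assume \eqref{eq:ind} for some $p\le T$. Set $L=K^b$ and $\ell=2C_0L\rho_p$, with
$0<b<a_p$ so small that $a_p-Cb\ge b$, where $C$ is the exponent in
\eqref{eq:ray}. If $\rho_{p+1}\le8\ell$, then \eqref{eq:ray} gives
$|R|\le\exp(-L^{1/3})$ on $\mathsf D(\rho_{p+1}/4)$.

Otherwise \eqref{eq:ray} gives this bound on $\mathsf D(\ell)$. By
\eqref{eq:clusters} we have $|\db R|\le\exp(-L^{1/3})$ on the whole annulus
$\ell/2<|\eta|<\rho_{p+1}$. Lemma \ref{lem:chain}, applied along the circle
$|\eta|=\ell$ with $w=\vartheta\ell$, gives $|R|\le C\exp(-cL^{1/3})$ on that
circle. Subtract the Cauchy transform of $\db R$ over the annulus and apply the
three circles theorem. Since $\log(\rho_{p+1}/\ell)\le C\log K$, we obtain
\[
|R|\le C\exp\big(-cL^{1/3}/\log K\big)\qquad
\text{for }\ell\le|\eta|\le\rho_{p+1}/2 .
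\]
This region contains $\mathsf D(\rho_{p+1}/4)$. In both cases \eqref{eq:ind} holds
for $p+1$, with $a_{p+1}=b/4$.

\smallskip\noindent\textbf{4. Reaching the real axis.}
Since $\rho>0$ is fixed, \eqref{eq:M} allows us to choose $\rho'$ with
$|\rho'-\rho|\le1/Q$ and $\dist(M(\om',\rho'),Q^{-1}\Z)\ge c/Q$ for all the
finitely many functions $M$. By \eqref{eq:ind} and \eqref{eq:ray},
\begin{equation}\label{eq:last}
|R|\le C\exp\big(-K^{a_{T+1}}Q^{-C}\big)\quad\text{on }\mathsf D(\rho').
\end{equation}
Let $\mathcal Z$ be the set of all crossing points on the circle $|\eta|=\rho'$,
and let $w_0(\eta)=\min\{1,\dist(\eta,\mathcal Z)+1/Q\}$. For $\eta$ on this circle
and $0<|\nu|\le K$ we claim that
\[
|\ii\om'\cdot\nu-\lambda_j|\ge cw_0(\eta),\qquad
|\ii\om'\cdot\nu-\lambda_j|\ge\tfrac32\gamma_\nu^2 .
\]
The first bound follows from \eqref{eq:cross} and Lemma \ref{lem:freq}(a). It
implies the second one if $\gamma_\nu\le Q^{-3/4}$. If $\gamma_\nu>Q^{-3/4}$, then
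$|\nu|\le(\log Q)^4$, and $(\om,\rho)\in\SSS$ gives the lower bound
$\gamma_\nu-C|\nu|/Q\ge\frac34\gamma_\nu\ge\frac32\gamma_\nu^2$.

Together, the two bounds give
$|\ii\om'\cdot\nu-\lambda_j|\ge\gamma_\nu^2+cw_0(\eta)/3$. As the $\lambda_j$ are
Lipschitz, the discs $D(\eta,c_1w_0(\eta))$ consist of $K$-regular points if $c_1$
is small; we also take $c_1\le\vartheta\rho/2$. Along the circle we have
$\int|d\eta|/w_0\le C\log Q$. Lemma \ref{lem:chain} and \eqref{eq:last} therefore
give
\[
|R(\om',\rho')|\le C\exp\big(-Q^{\tau a_{T+1}-C_1}\big),
\]
with $a_{T+1}$ and $C_1$ independent of $\tau$. Fix $\tau>C_1/a_{T+1}$ and let
$Q\to\infty$. Then $(\om',\rho')\to(\om,\rho)$, and so $R(\om,\rho)=0$.
\end{proof}

\begin{rmk}
The intervals in \eqref{eq:clusters} have left endpoints independent of $L$, and
their number is independent of $K$. This is why the loss in each crossing can be
paid for by lowering $L$, and why there is no restriction on $d$. Flatness is used
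at $\om'$, not at $\om$: this is the reason for Section \ref{sec:4}.
\end{rmk}

\section{Proof of Theorem \ref{thm:gen}}\label{sec:6}

Fix $\om_*\in D_\kappa\cap\Omega$ and a formal solution $\hat z$. The set
$\mathcal N$ will be specified in step 4. Choose boxes $O$ and $Y$ with rational
vertices containing $\om_*$ and $z_0$ in their interiors. For each triple
$(\kappa,O,Y)$ we fix once and for all a function $U$ as in Lemma \ref{lem:kam}.

\smallskip\noindent\textbf{1. The formal bifurcation equation.}
The Taylor series of $U(\om_*,\cdot)$ at $(y,\Lambda,\mu)=(z_0,0,0)$ contains no
conjugate variables and is real. By Lemma \ref{lem:kam}(a), the equations
$y+\av u=\av{\hat z}$ and $F_1=0$, with $\mu=\eta^q$, have a unique real formal
solution $\hat y(\eta),\hat\Lambda(\eta)$ with $\hat y(0)=z_0$ and
$\hat\Lambda(0)=0$. By Lemma \ref{lem:kam}(d), the series $\tilde z=\hat y+u$
solves $\Dom\tilde z=\mu X+F_0$, and it has the same average as $\hat z$.
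If $\tilde z-\hat z=O(\eta^j)$, then $\Dom(\tilde z-\hat z)-F_0=O(\eta^{j+1})$,
so both $F_0$ and $\tilde z-\hat z$ are $O(\eta^{j+1})$. Hence $\tilde z=\hat z$
and $F_0=0$.

By Puiseux's theorem, after replacing $\eta$ by a power of itself, the eigenvalues
of $\hat\Lambda$ are series $\hat\zeta_i'+\ii\hat\zeta_i''$, with
$\hat\zeta_i',\hat\zeta''_i\in\eta\R[[\eta]]$. We add them to the unknowns and set
\[
x=(y,\Lambda,\zeta',\zeta''),\qquad
\hat x=(\hat y,\hat\Lambda,\hat\zeta',\hat\zeta''),\qquad
\zeta_i=\zeta_i'+\ii\zeta_i'' .
\]
We regard $F$ as a function of $(\om,x,\eta)$. Let $\mathcal A$ be the countable
$\Q$-algebra generated by $\eta$, the coordinates of $x$, and the components of
$F$ and of all its derivatives $\partial_x^\alpha F$. Its elements are symmetric,
are holomorphic in all variables except $(\om,\Lambda)$, and satisfy (b) and (c)
of Lemma \ref{lem:kam}. For $h\in\mathcal A$ let $h[\hat x]\in\R[[\eta]]$ be
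obtained by substituting $\hat x$ in the Taylor series of $h(\om_*,\cdot)$. Set
\[
\gp=\{h\in\mathcal A:h[\hat x]=0\},\qquad\gp_0=\gp\cap\Q[x,\eta].
\]
The ideal $\gp$ contains the components of $F$. The ideal $\gp_0$ contains the real
and imaginary parts, taken coefficientwise, of the following polynomials in $x$:
the coefficients of $\det(\lambda-\Lambda)-\prod_i(\lambda-\zeta_i)$, and those
linear forms $\zeta_i$, $\zeta_i-\zeta_{i'}$ which vanish on $\hat x$. We label the
remaining forms by $j$, and let $q_j\ge1$ be their orders on $\hat x$.

\smallskip\noindent\textbf{2. A subsystem of maximal rank.}
The ideal $\gp_0$ generates a prime ideal of $\Q(\eta)[x]$, whose residue field
embeds in $\R((\eta))$. By the Jacobian criterion in characteristic zero
\cite[Section 16.6]{E}, there are $g_1,\dots,g_{s_0}\in\gp_0$, whose gradients
$\partial_xg_i[\hat x]$ are independent over $\R((\eta))$, and
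$h_0\in\Q[x,\eta]\setminus\gp_0$, such that
\begin{equation}\label{eq:jac}
h_0\,\gp_0\subset(g_1,\dots,g_{s_0})\quad\text{in }\Q[x,\eta].
\end{equation}
Complete them to a tuple $g=(g_1,\dots,g_s)$ in $\gp$ whose gradients form a basis
of the span of $\{\partial_xh[\hat x]:h\in\gp\}$. Reorder $x=(x',x'')$, with
$x'=(x_1,\dots,x_s)$, so that $\Delta=\det\partial_{x'}g$ satisfies
$\Delta[\hat x]\ne0$. Let $k$ be the order of $\Delta[\hat x]$. By maximality,
\begin{equation}\label{eq:D}
h\in\gp\quad\Longrightarrow\quad
D_ih:=\det\frac{\partial(g,h)}{\partial(x',x_i)}\in\gp\qquad(i>s).
\end{equation}

\smallskip\noindent\textbf{3. Solution of the subsystem.}
Choose $N$ so that $N'=N+1-k$ is larger than $k$, $N_0$, all the $q_j$, and the
order of $h_0[\hat x]$. Let $x_\xi(\eta)=\sum_{i=0}^N\xi_i\eta^i$, where
$\xi=(\xi_0,\dots,\xi_N)$ ranges in the linear space defined by the vanishing of
the $\Lambda$-component of $\xi_0$. Let $\xi_*$ be the $N$-jet of $\hat x$. Define
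\[
\Phi(\om,\xi,w,\eta)=\big({\rm adj}\,\partial_{x'}g(\om,x_\xi,\eta)\big)\;
g\big(\om,x_\xi+\eta^{N'}(w,0),\eta\big),\qquad w\in\C^s,
\]
where ${\rm adj}$ denotes the adjugate matrix. By Lemma \ref{lem:kam}(a),(b), the
Taylor series of $\Phi$ in $(\eta,\bar\eta)$ at $\eta=0$ has the form
$\sum\Phi_i\eta^i$, with $\Phi_i$ polynomial in $w$. Hence
\[
G=\eta^{-N-1}\Big(\Phi-\sum_{i\le N}\Phi_i\eta^i\Big)
\]
is $C^\infty$. We have
\begin{equation}\label{eq:Phi}
\Phi=\Phi|_{w=0}+\eta^{N'}\Delta(\om,x_\xi,\eta)\,w+O(\eta^{2N'}),\qquad
2N'\ge N+2 .
\end{equation}
So $G|_{\eta=0}=G_0(\om,\xi)+\Delta_k(\om,\xi)w$, where $\Delta_k$ is the
coefficient of $\eta^k$ in $\Delta(\om,x_\xi,\eta)$, and
$\Delta_k(\om_*,\xi_*)\ne0$. The implicit function theorem gives a symmetric smooth
solution $w(\om,\xi,\eta)$ of $G=0$ near $(\om_*,\xi_*,0)$. Its Taylor series in
$(\eta,\bar\eta)$ is the unique formal solution, and contains only powers of $\eta$.
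Set
\[
x(\om,\xi,\eta)=x_\xi(\eta)+\eta^{N'}(w(\om,\xi,\eta),0).
\]
If
\begin{equation}\label{eq:cond}
g(\om,x_\xi,\eta)=O(\eta^{N+1}),\qquad\Delta(\om,x_\xi,\eta)=O(\eta^k),
\end{equation}
then $\Phi_i=0$ for $i\le N$ by \eqref{eq:Phi}, and so
$g(\om,x(\om,\xi,\eta),\eta)=0$. Conditions \eqref{eq:cond} hold at $(\om_*,\xi_*)$.

We claim that the Taylor series $\tilde x$ of $x(\om_*,\xi_*,\eta)$ annihilates all
of $\gp$. Let $\tau$ be an indeterminate. The series
$\hat x+\tau(x_{\xi_*}-\hat x)$ is congruent to $\hat x$ modulo $\eta^{N+1}$. The
computation above, carried out formally over $\R[\tau]$, gives a unique correction
of its first $s$ components, of order at least $N'$, which solves $g=0$. Call the
result $x^\tau$. By uniqueness $x^0=\hat x$ and $x^1=\tilde x$. By Cramer's rule,
\[
\Delta[x^\tau]\,\partial_\tau\big(h[x^\tau]\big)
=\sum_{i>s}(D_ih)[x^\tau]\,(x_{\xi_*}-\hat x)_i .
\]
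Suppose that the least order in $\eta$ of $h[x^\tau]$, for $h\in\gp$, is a finite
number $o$. Since $\Delta[x^\tau]$ has order $k$, \eqref{eq:D} shows that
$\partial_\tau(h[x^\tau])$ has order at least $o+N+1-k>o$ for all $h\in\gp$.
As $h[x^0]=0$, the same holds for $h[x^\tau]$. This contradiction proves the claim.

\smallskip\noindent\textbf{4. Varying the frequency.}
Let $\mathcal B$ be the $\Q$-algebra generated by the coordinates of $\xi$, the
components of all derivatives $\partial_x^\alpha\partial_\eta^iF(\om,\xi_0,0)$, and
$1/\Delta_k$, on the open set where these are defined. It satisfies the assumptions
of Lemma \ref{lem:sec}. For $h\in\mathcal A$, it contains the Taylor coefficients
in $\eta$ of $h(\om,x_\xi,\eta)$ and of $h(\om,x(\om,\xi,\eta),\eta)$.

The algebra $\mathcal B$ is determined by $\kappa,O,Y,q,g,k,N$ and the ordering of
the coordinates. These data range over a countable set. We define $\mathcal N$ as
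the union of the corresponding exceptional sets of Lemma \ref{lem:sec}. It is a
null set, and does not depend on $\hat z$.

Assume now $\om_*\notin\mathcal N$. Take $\xi(\om)$ from Lemma \ref{lem:sec} and
write $x(\om,\eta)=x(\om,\xi(\om),\eta)$. Each of the above Taylor coefficients
which vanishes at $\om_*$ vanishes for all $\om\in\GG\cap B$. After shrinking $B$
and $\eta_0$, we have the following for $\om\in\GG\cap B$ and $|\eta|\le2\eta_0$.
\begin{itemize}
\item[(1)] Conditions \eqref{eq:cond} hold, so $g=0$ along $x(\om,\eta)$.
\item[(2)] Along $x(\om,\eta)$ one has $|\Delta|\ge c|\eta|^k$, and $h_0\ne0$ for
$\eta\ne0$. Indeed the coefficients below the leading one vanish, and the leading
one is continuous in $\om$.
\item[(3)] $F(\om,x(\om,\eta),\eta)$ is flat at $\eta=0$, by the claim in step 3.
\item[(4)] By (1), (2) and \eqref{eq:jac}, all of $\gp_0$ vanishes along
$x(\om,\eta)$. So the $\zeta_i$ are exactly the eigenvalues of $\Lambda$, and the
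forms which vanish on $\hat x$ are exactly zero.
\end{itemize}
For $\om\in B$ let $\lambda_j(\om,\eta)$ be the value of the $j$-th remaining form
at $x(\om,\eta)$, with the Taylor terms of order less than $q_j$ removed. As
$N'>q_j$, it has the form \eqref{eq:lambda}. For $\om\in\GG\cap B$ the removed terms
are zero. So by (4) the set $\Sigma(\Lambda(\om,\eta))$ consists of $0$ and the
$\lambda_j(\om,\eta)$, and $(\om,\Lambda(\om,\eta))$ is $K$-non-resonant whenever
$\eta$ is $K$-regular.

\smallskip\noindent\textbf{5. Conclusion.}
Let $\om\in\GG\cap B$. The components $x''$ are polynomials in $\eta$, so
differentiating $g=0$ gives
\[
\partial_{x'}g\;\db_\eta x'+\db_xg\;\overline{\partial_\eta x}=0 .
\]
By (2) and Lemma \ref{lem:kam}(c) we get
$|\db_\eta x|\le C|\eta|^{-k}\exp(-K^{1/3})$ at $K$-regular points $\eta\neq0$.
Together with (3), this shows that
\[
R(\om,\eta)=\eta^kF(\om,x(\om,\eta),\eta)
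\]
has property 1. By Lemma \ref{lem:main}, $F$ vanishes along $x(\om,\eta)$ for
$(\om,\eta)\in\SSS$. At these points $x$ is real and $(\om,\Lambda)$ is
non-resonant, so $E_1=E_2=0$. Therefore $z=y+u$, evaluated along $x(\om,\eta)$,
satisfies (ii). Statement (i) follows from $\tilde x=\hat x+O(\eta^{N'})$, step 1
and Lemma \ref{lem:kam}(a). Statement (iii) is Lemma \ref{lem:meas}. \qed

\section{Proof of Theorems \ref{thm:rot} and \ref{thm:ham}}\label{sec:7}

It remains to find formal solutions. We use two classical results.
The first is the real Nullstellensatz for formal power series \cite[Chapter IV]{R}.
If $\mathcal I\subset\R[[x]]$ is an ideal, and $h$ vanishes on every real formal
arc through the origin on which $\mathcal I$ vanishes, then
$h^{2l}+\sum g_i^2\in\mathcal I$ for some $l\ge1$ and finitely many
$g_i\in\R[[x]]$. The second is Artin's theorem \cite{A}: a system of real-analytic
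equations which has a formal solution has a convergent one with the same constant
term.

\begin{lemma}\label{lem:LS}
Let $W=\sum_{j\ge0}\mu^jW_j(\beta)$ be a formal series whose coefficients are
real-analytic on $\T^r$. Then $\partial_\beta W=0$ has at least $r+1$ solutions,
distinct modulo $2\pi\Z^r$, which are real formal power series in a root of
$\mu>0$.
\end{lemma}

\begin{proof}
Suppose that there are only finitely many solutions
$\hat\beta_1,\dots,\hat\beta_p$, possibly none. Put $\mu=s^{2q}$, with $q$ such that
they all are series in $s^2$. Every real formal arc $(\beta,s)$ in
$\partial_\beta W=0$ either has $s=0$ or is a reparametrisation of an arc of the
form $(\hat\beta_j,s)$. We use a tilde to denote a $C^\infty$ function with a given
Taylor series in $s$.

Let $h$ be a series in $s$, with coefficients analytic on $\T^r$, which vanishes on
all these arcs through a point $(\beta_0,0)$. Then there is $l$ such that, for every
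$N$,
\begin{equation}\label{eq:loj}
|\tilde h|^{2l}\le C_N\big(|\partial_\beta\tilde W|+|s|^N\big)
\quad\text{in a neighbourhood of }(\beta_0,0)\text{ depending on }N .
\end{equation}
Indeed, let $h^{(N)}$ and $W^{(N)}$ be the truncations modulo $s^N$, which are
analytic. By the Nullstellensatz the equation
\[
(h^{(N)})^{2l}+\sum g_i^2=\sum k_i\,\partial_{\beta_i}W^{(N)}+s^Nk_0
\]
has a formal solution $(g_i,k_i)$, with $l$ independent of $N$. By Artin's theorem
it has a convergent one, and \eqref{eq:loj} follows.

Let $V$ and $V'$ be the unions of the open balls of radii $\rho$ and $2\rho$ about
the points $\hat\beta_j(0)$. Take $\rho$ so small that the distinct larger balls are
embedded and have disjoint closures. Apply \eqref{eq:loj} with $h=s$ at the points
of $\T^r\setminus V$. By compactness there is $L$ such that
$|\partial_\beta\tilde W|\ge s^L$ outside $V$, for small $s>0$.
Next apply it with $h=s\prod_j(W-v_j)$, where $v_j=W(\hat\beta_j)$, at all points
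of $\T^r$. By compactness, $\tilde h=O(s^N)$ on the critical set of
$\tilde W(\cdot,s)$, for every $N$. So, for small $s>0$, the critical values lie in
the interiors of at most $p$ disjoint intervals $[a,b]$, each of length
$O(s^{L+1})$.

Let $\cat$ denote the Lusternik--Schnirelmann category in $\T^r$. The category of
the sublevel sets of $\tilde W(\cdot,s)$ is constant between these intervals. A
descending gradient line which starts in $\{\tilde W\le b\}\setminus V'$ cannot
reach $V$ while $\tilde W\ge a$, since it would lose at least $\rho s^L>b-a$.
Outside $V$ the function decreases at a rate at least $s^{2L}$. So the flow deforms
$\{\tilde W\le b\}\setminus V'$ into $\{\tilde W\le a\}$. As
$\cat\overline{V'}\le1$, we get
$\cat\{\tilde W\le b\}\le\cat\{\tilde W\le a\}+1$. Hence $r+1=\cat\T^r\le p$.
\end{proof}

Write $\e=\pm\mu^2$ with $\mu>0$, and treat the two signs separately. Both problems
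take the form
\begin{equation}\label{eq:scaled}
\Dom\psi=\mu\,\partial_p\mathcal H,\qquad
\Dom p=-\mu\,\partial_\psi\mathcal H,\qquad
\mathcal H=\tfrac12\,p\cdot S(\om)p+\mathcal V(\theta,\psi,\om)+O(\mu),
\end{equation}
with $S$ invertible and $\mathcal H$ analytic. This is a case of \eqref{eq:gen}.
For \eqref{eq:rot} take $\psi=\beta$, $\mu p=\dot\beta$ and
$\mathcal H=\frac12|p|^2\pm f(\theta,\psi)$. For \eqref{eq:ham} take
$\varphi=(\theta,0)+\psi$, $J=J_0+\mu p$ and
\[
\mathcal H=\mu^{-2}\big(H_0(J_0+\mu p)-H_0(J_0)-\mu\,\partial_JH_0(J_0)\cdot p\big)
\pm f\big((\theta,0)+\psi,J_0+\mu p,\pm\mu^2\big).
\]

Let $\om\in D_\kappa$. For any constant $\psi_0$ there are unique formal series
$\psi=\psi_0+\sum_{j\ge1}\mu^j\psi_j$, with $\av{\psi_j}=0$, and
$p=\sum_{j\ge1}\mu^jp_j$, which solve the range equations
\[
\Dom\psi=\mu\,\partial_p\mathcal H,\qquad
\Dom p=-\mu\big(\partial_\psi\mathcal H-\av{\partial_\psi\mathcal H}\big).
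\]
Indeed, the second equation determines $p_j-\av{p_j}$ from lower orders. The first
one reads $\Dom\psi_{j+1}=Sp_j+{}$lower orders, and determines $\av{p_j}$ and then
$\psi_{j+1}$. The coefficients are analytic and periodic in $(\theta,\psi_0)$. Set
\[
W(\psi_0)=\av{\mu^{-1}p\cdot\Dom\psi-\mathcal H}.
\]
Integrating by parts and using the range equations and $\av\psi=\psi_0$, we find
$\partial_{\psi_0}W=-\av{\partial_\psi\mathcal H}$. So formal critical points of $W$
give formal solutions of \eqref{eq:scaled}. For \eqref{eq:ham}, the substitution
$(\psi,p)(\theta)\mapsto(\psi(\theta+\theta_0)+(\theta_0,0),\,p(\theta+\theta_0))$
preserves the range equations and $W$. So $W$ depends only on the last $r$
components of $\psi_0$. In both cases Lemma \ref{lem:LS} yields $r+1$ formal
solutions for which the last $r$ components of $\av\psi$, which we call $\beta_0$,
are distinct modulo $2\pi\Z^r$.

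Let $\om_*\in D_\kappa\cap\Omega\setminus\mathcal N$. Apply Theorem \ref{thm:gen} to
these formal solutions, with $N_0$ so large that the truncations of the series
$\beta_0$ are still distinct, and intersect the cubes $B$. The coefficients of the
expansions of the true averages $\beta_0$ are continuous in $\om$. After shrinking
$B$, these averages are therefore distinct for each $\om\in B$ and
$0<\mu<\mu_1(\om)$. Distinct averages give distinct solutions of \eqref{eq:rot}.
They also give distinct tori, since $\beta_0$ is the time average of the last $r$
angles along any orbit on the torus. A translation of $\theta$ puts the tori in the
form \eqref{eq:tori}.

Countably many of the sets $B\cap D_\kappa$ cover almost all of $\Omega$. Split a
subset of full measure into measurable pieces, each contained in one of them.
Over each piece, let $\EE$ consist of the pairs $(\om,\e)$ for which all $r+1$
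functions are solutions by Theorem \ref{thm:gen}(ii) and have distinct averages.
Theorem \ref{thm:gen}(iii) gives Definition \ref{def:ab}(i), with a smaller
exponent. By dominated convergence it also gives Definition \ref{def:ab}(ii).

Finally we check the size of the solutions, on slightly smaller strips. For
\eqref{eq:rot} we have $\Dom^2b=O(\e)$ and $\av b=0$, so $b=O(\e)$ as
$\om\in D_\kappa$. For \eqref{eq:ham} we have $v=O(\mu)$, and so
$\Dom v=O(\e)$ and $\Dom u=Sv+O(\e)$. These equations give in turn that $v-\av v$,
$\av v$ and $u$ are $O(\e)$, if $u$ is normalised by $\av u=0$. \qed

\appendix
\section{Proof of Lemma \ref{lem:kam}}\label{app}

Choose $\sigma$ so that $X$ is holomorphic and bounded for $|\im\theta|<3\sigma$,
$|\mu|<4\sigma$, and $(\om,z)$ within $4\sigma$ of $O\times Y$. We let $(\om,y)$ vary
within $2\sigma$ of $O\times Y$, with $\|\Lambda\|<2$ and $|\mu|<2\mu_0$. The lemma
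will hold on the domain of half this size. Set
\[
K_l=2^lK_0,\qquad\sigma_0=2\sigma,\qquad\sigma_{l+1}=\sigma_l-K_l^{-1/8},\qquad
\epsilon_l=\exp(-K_l^{1/2}),
\]
with $K_0$ large, so that $\sigma_l>\sigma$. Let $\|\cdot\|_l$ be the sup norm on
$|\im\theta|<\sigma_l$. Let $\mathcal R_l(c)$ be the set of $(\om,\Lambda)$ such that
$|\ii\om\cdot\nu-\lambda|\ge c\gamma_\nu^2$ for $\lambda\in\Sigma(\Lambda)$ and
$0<|\nu|\le K_l$. On $\mathcal R_l(1/4)$, Cramer's rule gives
\begin{equation}\label{eq:inv}
\|(\ii\om\cdot\nu-\Lambda)^{-1}\|+\|(\ii\om\cdot\nu-\ad\Lambda)^{-1}\|
\le C\exp(C|\nu|^{1/4}),\qquad0<|\nu|\le K_l .
\end{equation}

\smallskip\noindent\textbf{1. The iteration.}
Start from $U_0=(0,1,0,\Lambda)$. Its errors \eqref{eq:E} are $O(\mu)$, hence at most
$\epsilon_0$ if $\mu_0$ is small. Suppose that $U_l=(u,P,F_0,F_1)$ is close to $U_0$
and has errors at most $\epsilon_l$ in the norm $\|\cdot\|_l$. On the interior of
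$\mathcal R_l(1/4)$ define
\[
U_{l+1}=U_l+(Pv,\,PV,\,\delta F_0,\,\delta F_1)
\]
as follows. With $\Pi$ the projection on the modes $0<|\nu|\le K_l$, set
\begin{align*}
f_1&=P^{-1}(\delta F_0+\delta F_1u-E_1),&
v&=(\Dom-\Lambda)^{-1}\Pi f_1,\\
f_2&=P^{-1}\big(\delta F_1P+\mu\,\partial_z^2X[Pv]\,P-E_2\big),&
V&=(\Dom-\ad\Lambda)^{-1}\Pi f_2,
\end{align*}
and fix $(\delta F_0,\delta F_1)$ by requiring $\av{f_1}=0$ and $\av{f_2}=0$.

By \eqref{eq:inv}, the operator $(\Dom-\Lambda)^{-1}\Pi$ is bounded from the strip of
width $\sigma$ to the real torus, uniformly in $l$ and $K_0$. So the two conditions
form an affine system whose linear part differs from the identity by
$O(\|u\|_l+\|P-1\|_l+|\mu|)$. It has a unique solution, of size at most
$C\epsilon_l$. Using \eqref{eq:inv} again, we get
\begin{equation}\label{eq:step}
\|U_{l+1}-U_l\|_l\le\epsilon_l\exp(CK_l^{1/4}).
\end{equation}
Substitute $U_{l+1}$ in \eqref{eq:E} and use
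$\Dom P-(\mu\partial_zX+F_1)P=E_2-P\Lambda$. The new errors are
\[
-P(1-\Pi)f_1+E_2v,\qquad-P(1-\Pi)f_2+E_2V,
\]
up to terms quadratic in $U_{l+1}-U_l$. As $f_1$ and $f_2$ have zero average, the new
errors are bounded in the norm $\|\cdot\|_{l+1}$ by
\[
\exp(CK_l^{1/4})\big(\epsilon_l^2+\epsilon_l\exp(-\tfrac12K_l^{7/8})\big)
\le\epsilon_{l+1},
\]
if $K_0$ is large. The sum of the bounds \eqref{eq:step} is as small as we wish, so
the induction continues. Each $U_l$ is holomorphic and symmetric, and equals $U_0$
for $\mu=0$.

\smallskip\noindent\textbf{2. The extension.}
Eigenvalues are H\"older continuous functions of the matrix. So, for fixed $c'<c$,
the distance from $\mathcal R_l(c)$ to the complement of $\mathcal R_l(c')$, in our
bounded domain, is at least $\exp(-CK_l^{1/4})$. Hence there are smooth
conjugation-invariant functions $\chi_l',\chi_l''$ of $(\om,\Lambda)$, with values in
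$[0,1]$ and $C^k$ norms at most $C_k\exp(C_kK_l^{1/4})$, such that
\begin{itemize}
\item $\chi'_l=1$ near $\mathcal R_l(1)$, and $\chi'_l$ is supported in
$\mathcal R_l(3/4)$;
\item $\chi''_l=1$ near $\mathcal R_l(3/4)$, and $\chi''_l$ is supported in
$\mathcal R_l(1/2)$.
\end{itemize}
Set $\chi_l(\om,\Lambda)=\chi'_l(\om,0)\chi''_l(\om,\Lambda)$. Since
$0\in\Sigma(\Lambda)$, we have $\chi_l=1$ near $\mathcal R_l(1)$. Moreover $\chi_l$ is
independent of $\Lambda$ near any point $(\om,0)$, because there either $\chi_l''=1$
or the first factor vanishes identically. Define
\[
U=U_0+\sum_{l\ge0}\chi_l\,(U_{l+1}-U_l).
\]
By \eqref{eq:step} and Cauchy's estimates, the $l$-th term has $C^k$ norm at most
$C_k\exp(-K_l^{1/2}/2)$. So $U$ is $C^\infty$ and satisfies (a). Each term is
holomorphic in $\Lambda$ near $\Lambda=0$, which gives (b). Near a $K$-non-resonant
point the terms with $K_l\le K$ are holomorphic, and summing the others gives (c).

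Finally, at a non-resonant point the derivatives of $U_l$ converge to those of $U$.
The errors of $U_l$ are holomorphic and bounded by $\epsilon_l$ on a polydisc of
radius $\exp(-CK_l^{1/4})$ about that point, so all their derivatives there tend to
zero. This proves (d). \qed

\end{document}
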